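\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\br}[1]{\par\medskip\refstepcounter{equation}\noindent{\bf (\theequation) #1.}\ }
\newcommand{\bs}[1]{\br{#1}\begingroup\em}
\newcommand{\es}{\endgroup\par\medskip}
\newcommand{\pf}{\noindent{\em Proof}. }
\newcommand{\fp}{\hfill$\Box$\par\medskip}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\cL}{\mathcal L}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Sq}{\operatorname{Sq}}
\newcommand{\Res}{\operatorname{Res}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent
{\LARGE\bf Berger's conjecture for the three-sphere\\[3pt]
and the complex projective spaces}

\bigskip\bigskip

\noindent
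Let $M$ be a closed, simply connected Riemannian manifold on which every
geodesic is closed. Berger conjectured that the prime geodesics of $M$ must
all have the same length. This paper proves the conjecture when $M$ has
dimension 3, and when $M$ has the rational cohomology ring of $\C P^m$ with
$m\ge2$. Together with earlier results, this settles it in dimension 4 and in
every dimension not divisible by 4.

The general reference for these manifolds is the book of Besse \cite{be}.
Wadsley \cite{wa} showed that their geodesics have a common period. Gromoll and
Grove \cite{gg} proved the conjecture for $S^2$. Radeschi and Wilking \cite{rw}
proved it for spheres of dimension at least 4, using equivariant Morse theory
on the free loop space and Wilking's theorem on the parity of the index
\cite{wi}. Their proof does not cover $S^3$ or the projective spaces, and to my
knowledge no other case has been established.

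The idea added here comes from Thaddeus's work on the moduli space of flat
connections \cite{th}. He has a Bott--Morse function and a circle action which
does not extend over its extrema, and he makes up for the missing symmetry with
a parity argument. An involution acts on the Morse spectral sequence, its signs
on the Thom classes are computed, and differentials between classes of opposite
sign must vanish. In our situation the circle action is the geodesic flow,
which does not extend over the zero section of $TM$, and the involution
reverses loops. We run his argument backwards. The signs on the abutment are
known, and they restrict the critical submanifolds that can occur.

For $S^3$, parity eliminates all isolated short geodesics, and a Steenrod
square disposes of the one configuration that remains. For $\C P^m$, parity
shows that a certain Jordan block has even size. An independent computation,
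with a hypergeometric equation and a large prime, shows that the size is odd
unless the block is as long as the whole space of geodesics allows.

Several other ideas are borrowed. The Morse-theoretic framework and the index
estimates are those of \cite{rw}. Local systems which annihilate the homology
of the loop space appear in Albers--Frauenfelder--Oancea \cite{afo}. The
difference operators on the equivariant homology of its infinite cyclic cover
are due to Givental \cite{gi}. Iteration by large primes is used in
\cite{rw,mr}, and the Smith inequality is applied to closed Reeb orbits in
\cite{cgg}.

The conjecture remains open for manifolds with the cohomology of $\mathbb HP^m$,
$m\ge2$, or of the Cayley plane. Their loop spaces are simply connected, so the
local systems used below are not available.

The paper is arranged as follows. Section \ref{bkg} recalls the index formula
and states the main theorem. Section \ref{spec} describes the spectral sequence
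of the energy function, and \S\ref{three} treats the three-sphere. The case of
$\C P^m$ occupies three sections: \S\ref{parity} gives the parity argument,
\S\ref{hyper} derives the hypergeometric equation, and \S\ref{primes} compares
the two. Finally, \S\ref{final} deduces the statement about dimensions.

Coefficients are rational except where another ring is named.

\section{The geodesic flow and the energy function}\label{bkg}

Let $n=\dim M\ge3$, let $Y$ be the unit tangent bundle, and let $\varphi_t$ be
the geodesic flow. Scale the metric so that the least common period is 1. Then
$S^1=\R/\Z$ acts effectively on $Y$, and an orbit with isotropy group $\Z/b$ is
a prime geodesic of length $1/b$. Only finitely many $b$ occur. Berger's
conjecture says that the action is free.

The involution $\iota(v)=-v$ extends this to an action of ${\rm O}(2)$. No
geodesic is its own reverse, so $\iota$ preserves no orbit of $S^1$.
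Equivalently, every reflection in ${\rm O}(2)$ acts freely.

Let $\La$ be the free loop space of $M$, with $M\subset\La$ the constant loops.
The group ${\rm O}(2)$ acts on it by reparametrization, and we write $\iota$
again for reversal. The {\em level} of a loop $c$ is
$(\int_0^1|\dot c|^2)^{1/2}$. Let $\La^t$ and $\La^{<t}$ be the sets of loops
of level at most $t$ and less than $t$. The energy is a Bott--Morse function
\cite{wi,rw}, and its critical set at level $t>0$ is the fixed set of
$\varphi_t$ in $Y$. The components $F$ of these sets will be called {\em
critical components}. They are contact submanifolds of $Y$, hence
odd-dimensional, and $F/S^1$ is a symplectic orbifold. At an integer level $k$
the critical set is a copy $Y_k$ of $Y$.

\bs{Lemma}\label{index}
Every critical component has index congruent to $n-1$ modulo $2$, and there is
an integer $\la$ with the following properties.

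{\rm(a)} The index of $Y_k$ is $2\la k-n+1$.

{\rm(b)} Let $n$ be even. If $F$ has level less than $k$, then
$\ind F+\dim F\le2\la k$. If $F$ has level greater than $k$, then
$\ind F\ge2\la k+1$.

{\rm(c)} Let $n=3$, and let $c$ be a prime geodesic of length $1/b<1$ whose
Poincar\'e map has the eigenvalue $1$. Then $\la$ is prime to $b$, and
$\ind c^a=2\lfloor a\la/b\rfloor$ whenever $b\nmid a$.
\es

\pf Let $c$ be prime of length $1/b$, and trivialize the contact distribution
along it by an orthonormal frame of the normal bundle. The Morse index of $c^a$
equals the lower semicontinuous Conley--Zehnder index of the linearized flow in
this trivialization \cite{liu,lo}. The Poincar\'e map has order $b$. So the
linearized flow along $c$ is homotopic, with fixed endpoints, to a conjugate of
$s\mapsto{\rm diag}(e^{2\pi i\theta_1s},\dots,e^{2\pi i\theta_{n-1}s})$, where
$b\theta_j\in\Z$. Therefore
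$$\ind c^a=\sum_j\big(2\lceil a\theta_j\rceil-1\big),\qquad
\dim F-1=2\,\#\{j: a\theta_j\in\Z\},$$
where $F$ is the component containing $c^a$. This gives the parity. Put
$\la=b\sum\theta_j$. Then (a) holds, and $\la$ is independent of $c$ because
$Y$ is connected. The formulas also give
$$\ind c^{a+kb}=\ind c^a+2\la k,\qquad
\ind c^a+\dim F-1+\ind c^{kb-a}=2\la k\quad(0<a<kb).$$
When $n$ is even all indices are odd, hence positive, and (b) follows. In (c)
we may take $\theta_1\in\Z$. Then $\theta_2$ has denominator exactly $b$, and
both claims follow. \fp

\bs{Main Theorem}\label{main}
Suppose that $\dim M=3$, or that $H^*(M)\cong H^*(\C P^m)$ as rings for some
$m\ge2$. Then all prime geodesics of $M$ have the same length.
\es

\section{The spectral sequence of the energy}\label{spec}

Let $N\to F$ be the negative bundle of a critical component, and $o$ its
orientation sheaf. The filtration of $\La$ by level gives a spectral sequence
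abutting to $H^*(\La,M)$, to which $F$ contributes $H^{*-\ind F}(F;o)$. There
are similar spectral sequences for sublevel sets, for local coefficients, for
homology, and for the $S^1$-equivariant theories. Reversal acts on all of them.
We write $u$ for the generator of $H^2(BS^1;\Z)$, so that $\iota^*u=-u$.
Sublevel sets have the equivariant homotopy type of finite complexes, so Smith
theory \cite{br} applies to them.

\br{Iteration}\label{iter}
The fixed set of $\Z/a$ on $\La^{at}$ is a copy of $\La^t$, embedded by
$c\mapsto c^a$. Hence $N(c)$ is the $\Z/a$-invariant part of $N(c^a)$. If $a$
is odd, its complement is naturally a complex vector space, so the two negative
bundles have the same orientation sheaf. If $a$ is even, the sign
representation of $\Z/a$ occurs in $N(c^a)$ with multiplicity
$\ind c^2-\ind c$. This is even by Lemma \ref{index}. So isotropy groups always
preserve the orientation of $N$.
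\medskip

The abutment depends only on the homotopy type of $M$. A simply connected
3-manifold is a homotopy sphere, so in dimension 3 we may use the round metric
to compute it.

\bs{Lemma}\label{round}
Let $\dim M=3$ and $\mathcal H^*=H^*_{S^1}(\La,M)$.

{\rm(a)} The Poincar\'e series of $\mathcal H^*$ is $t^2+2t^4+2t^6+\cdots$, and
$\iota$ acts on $\mathcal H^{2j}$ as the scalar $(-1)^j$.

{\rm(b)} There is a class $\sigma\in H^2_{S^1}(\La,M;\F_2)$ with $u\sigma\ne0$
and $\Sq^2(u\sigma)=0$.
\es

\pf For the round metric, $Y/S^1$ is the Grassmannian $G\cong S^2\times S^2$ of
oriented planes $\gamma\subset\R^4$. The negative bundle of $Y_k$ is
$\gamma^\perp\otimes W_k$, where $W_k$ consists of the trigonometric
polynomials of degree less than $k$. Thus $Y_k$ contributes $H^*(G)$ shifted by
$4k-2$. All these degrees are even, so the spectral sequence degenerates and
gives the stated series.

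Reversal changes the orientations of $\gamma$ and $\gamma^\perp$. Their Euler
classes generate $H^*(G)$, so $\iota$ acts on $H^{2i}(G)$ as $(-1)^i$. Since
$\dim W_k$ is odd and $\gamma^\perp$ has even rank, it acts on the Thom class
as $-1=(-1)^{2k-1}$. This proves (a).

Since $\ind Y_2=6$, the cohomology of $(\La,M)$ agrees with that of $(\La^1,M)$
in degrees at most 4. Let $\sigma$ be the Thom class of $\gamma^\perp$ modulo
2. On $G$ we have $w_2(\gamma^\perp)=w_2(\gamma)=u\ne0$. Hence
$\sigma^2=u\sigma\ne0$, and $\Sq^2(u\sigma)=u^2\sigma+u\sigma^2=0$. \fp

\section{Proof of the main theorem in dimension three}\label{three}

Let $\dim M=3$, so that $Y$ is homotopy equivalent to $S^3\times S^2$. The
Gysin sequence shows that $D=Y/S^1$ has Betti numbers $1,0,2,0,1$. The first
lemma is a special case of results in \cite{rw}, but it is quickly proved.

\bs{Lemma}\label{perfect}
Every negative bundle is equivariantly orientable, and the spectral sequence
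for $\mathcal H^*$ degenerates. If $F$ is a $3$-dimensional critical component,
then $F/S^1$ is a $2$-sphere.
\es

\pf Such an $F$ is a component of the fixed set of $\Z/p$ on $Y$ for some prime
$p$. By the Smith inequality, its Betti numbers modulo $p$ add up to at most 4.
If the oriented surface $F/S^1$ has genus $g$, they add up to at least $2+4g$.
So $g=0$.

By (\ref{iter}), the orientation sheaf of any critical component $F$ descends
to $F/S^1$. If $F\ne Y$, this quotient is a point or a sphere, and $Y$ itself
is simply connected. So the sheaf is trivial. In each case $H^*(F/S^1)$ lies in
even degrees, and all indices are even. \fp

\br{The parity argument}\label{par3}
Suppose that $\iota$ interchanged two critical components, of index $2j$ say.
Their Thom classes would span a plane in the associated graded of
$\mathcal H^{2j}$ on which $\iota$ has both eigenvalues $\pm1$. This
contradicts Lemma \ref{round}(a). So $\iota$ preserves every critical
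component. Since it preserves no orbit, no critical component is a circle.

It follows that the points of $Y$ with nontrivial isotropy form a disjoint
union of 3-manifolds $F$, each with a constant isotropy group $\Z/b$. Indeed, a
point of $F$ with a larger isotropy group would lie on a critical component of
smaller dimension. Each $F$ is then a principal circle bundle over the sphere
$S=F/S^1$. Its Euler number $q$ is positive, because the contact form is a
connection whose curvature is the symplectic form of $S$.

Moreover $q$ is even. Otherwise $F$ would be a homology sphere modulo 2, and no
such sphere admits a free action of $\Z/2\times\Z/2$ \cite{br}. But the group
${\rm O}(2)/(\Z/b)$ acts freely on $F$.

Finally, $\mathcal H^0=0$, so no index is zero. By Lemma \ref{index}(c) this
means that $\la>b$.

\bs{Lemma}\label{one}
There is at most one such $F$.
\es

\pf Each isotropy group acts on a slice $\C^2$ by rotating one factor. So $D$
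is a closed oriented 4-manifold, which can be smoothed compatibly with $\iota$.
The involution is free and preserves the orientation. The quotient $D/\iota$
has $b_1=0$ and Euler characteristic 2, hence $b_2=0$. Its double cover $D$
therefore has signature zero.

Give the contact distribution $\zeta$ an invariant compatible complex
structure. The line bundle $\det\zeta$ is trivial, and by the definition of
$\la$ the circle acts on it with weight $\la$. Write
$\zeta|_F=\zeta_F\oplus\nu$, where $\zeta_F$ is tangent to $F$. The $b$th
powers of these line bundles descend to $S$. There $(\det\zeta)^b$ has degree
$\la q$, the bundle $\zeta_F^b$ has degree $2b$, and $\nu^b$ is the normal
bundle of $S$ in $D$. Hence
$$S\cdot S=\la q-2b\ge2(\la-b)>0.$$
Two disjoint spheres of this kind would make the intersection form of $D$
positive definite, since $b_2(D)=2$. \fp

\br{The last configuration}\label{last}
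Suppose that $F$ exists. The critical levels are then the numbers $a/b$, and
each has a single component. Since $\la>b$, Lemma \ref{index} shows that the
indices increase strictly with $a$. By Lemmas \ref{round}(a) and \ref{perfect},
the first index is 2. The first component contributes only one class to
$\mathcal H^4$, so the second index is 4. All later indices are at least 6.

Put $X_1=\La^{1/b}$ and $X_2=\La^{2/b}$. For the rest of this section use
equivariant cohomology with coefficients in $\F_2$. Then
$H^*(X_1,M)=H^{*-2}(S)$, and $u$ acts on it as zero because $q$ is even. So
$u\sigma$ vanishes on $X_1$. It does not vanish on $X_2$, since
$H^4(\La,X_2)=0$. Hence $u\sigma|_{X_2}$ is the image of the Thom class $U$
which spans $H^4(X_2,X_1)$.

Now $H^5(X_1,M)=0$, so $H^6(X_2,X_1)$ injects into $H^6(X_2,M)$. By Lemma
\ref{round}(b) it follows that $\Sq^2U=0$. That is, the negative bundle at
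level $2/b$ has vanishing equivariant Stiefel--Whitney class $w_2$.

Restrict this class to the orbit of $c^2$, where $c$ is a prime geodesic in
$F$. The isotropy group is $\Z/2$. By (\ref{iter}), $N(c^2)$ is the sum of two
trivial representations and two sign representations. Its class $w_2$ is the
nonzero element of $H^2(B\Z/2)$, which is a contradiction. So $S^1$ acts freely
on $Y$, and the main theorem holds in dimension 3. \fp

The configuration just excluded is modelled by the link of the singularity
$z_0^{2b}+z_1^2+z_2^2+z_3^2=0$. Uebele \cite{ue} distinguished these links from
one another by their symplectic homology modulo 2, and the Steenrod square
plays a similar part here.

\section{The parity argument for complex projective spaces}\label{parity}

From now until \S\ref{final}, let $H^*(M)=\Q[x]/(x^{m+1})$ with $m\ge2$, where
$x$ generates $H^2(M;\Z)$. Thus $n=2m$ and $Y$ is simply connected. All indices
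are odd, so $\la\ge m$ by Lemma \ref{index}(a). We pull $x$ back to $\La$ by
evaluation at the base point.

A prime $\ell$ is called {\em large} if it exceeds a bound depending only on
the Riemannian manifold $M$. To begin with, we require that $\ell>2m+2$, that
$\ell$ divide the order of no isotropy group in $Y$, and that
$H^*(M;\Z_{(\ell)})=\Z_{(\ell)}[x]/(x^{m+1})$. The bound will be raised once
more in \S\ref{primes}.

The class $x$ defines a surjection $\pi_1(\La)=\pi_2(M)\to\Z$ with finite
kernel, whose order is prime to every large $\ell$. Let $\tilde\La$ be the
corresponding cover and $T$ a generator of its deck group. The preimage
$\tilde X$ of a subset $X\subset\La$ has homology which is a module over
Laurent polynomials in $T$. The preimage of $M$ is the union of the copies
$M_a=T^aM_0$. The action of ${\rm O}(2)$ lifts so as to fix $M_0$, and then
$\iota M_a=M_{-a}$. Every nonzero element $\tau$ of a field defines a local
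system $\cL_\tau$ on $\La$, and $\cL_{-1}$ is ${\rm O}(2)$-equivariant.

\bs{Lemma}\label{acyclic}
The cover is trivial over every critical component. If $\tau\ne1$, then
$H^*(\La;\cL_\tau)=0$.
\es

\pf Some iterate of a critical component lies in one of the simply connected
manifolds $Y_k$. Iteration multiplies the homomorphism $\pi_1(\La)\to\Z$ by a
positive integer, so the first claim follows.

The based loop space $\Omega M$ is a connected H-space. So $T$ acts trivially
on the homology of its infinite cyclic cover, and
$H^*(\Omega M;\cL_\tau)=0$ by the Wang sequence. Now apply the Serre spectral
sequence of $\La\to M$. \fp

\bs{Proposition}\label{cyclic}
Let $\tau\ne0,1$ belong to a field whose characteristic is zero or large, and
let $k\ge1$ be an integer. Then $V^*=H^*(\La^k;\cL_\tau)$ has a basis
$w,xw,\dots,x^mw$, where $w$ has degree $2\la k$.
\es

\pf Since $\chi(M)=m+1$ is invertible, $H^*(Y)$ is one-dimensional in degrees
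$0,2,\dots,2m-2$ and $2m+1,2m+3,\dots,4m-1$, and is zero otherwise. By Lemma
\ref{acyclic}, $V^j\cong H^{j+1}(\La,\La^k;\cL_\tau)$, which vanishes for
$j<2\la k$ by Lemma \ref{index}(b). By the same lemma, $\La^{<k}$ has no
cohomology in degrees above $2\la k$. So in those degrees $V^*$ is given by the
odd cohomology of $Y_k$, which lands in degrees $2\la k+2,\dots,2\la k+2m$.
Critical components have Euler characteristic zero, so $V^*$ has Euler
characteristic $m+1$. Hence $V^{2\la k}$ is one-dimensional too.

It remains to show that $x^mV^{2\la k}\ne0$. Let $\pi:\hat M\to M$ be the
circle bundle with Euler class $x$, and denote its pullbacks by hats. Then
$\hat M$ is a homology $(2m+1)$-sphere, with a generator $y$ satisfying
$\pi_*y=x^m$. Since $\hat Y$ is a $(2m-1)$-sphere bundle over $\hat M$, there
is a class $z\in H^{2m-1}(\hat Y)$ such that $yz$ spans the top cohomology. By
the Thom isomorphism for $Y_k$, the class $z$ gives a class
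$\hat w\in H^{2\la k}(\hat\La^k;\cL_\tau)$. As $V^{2\la k-1}=0$, the Gysin
sequence shows that $\hat w=\pi^*w$ for some $w$. Then
$x^mw=\pm\pi_*(y\hat w)$. This is the image of the top class $\pi_*(yz)$ of
$Y_k$, which is nonzero in $V^*$. \fp

We have not shown that the negative bundles are orientable, so a critical
component might contribute nothing to the rational spectral sequence. Let $t_0$
be the first positive level at which
$$A=\bigoplus_{F\text{ of level }t_0}H_{S^1}^{*-\ind F}(F;o)$$
is nonzero, and let $t_1$ be the next critical level. Since $Y_1$ contributes,
$t_0\le1$. The vector space $A$ is finite-dimensional, and $u$ acts on it
nilpotently. Let $e_1\ge\dots\ge e_s$ be the sizes of its Jordan blocks.

\bs{Proposition}\label{even}
The module $A$ lies in odd degrees, $s\le m$, and $e_1$ is even. Moreover, some
component of level $t_0$ has index $1$.
\es

\pf Write $Z=\La^{t_0}$ and $\cL=\cL_{-1}$. Choose a large prime $\ell$ and an
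integer $k$ with $t_0<k/\ell<t_1$. The fixed set of $\Z/\ell$ on $\La^k$ is
homotopy equivalent to $Z$, and $\cL$ restricts to $\cL^\ell=\cL$ on it. Apply
the Smith inequality to the anti-invariant cohomology of the double cover
defined by $\cL$. By Proposition \ref{cyclic}, it gives
$\dim H^*(Z;\cL)\le m+1$ over $\F_\ell$, and hence over $\Q$.

On the other hand, the Euler characteristic of $H^*(Z;\cL)$ is $m+1$. So is the
Lefschetz number of $\iota$, because $\iota$ fixes $M$ and acts freely on the
critical components. Therefore $H^*(Z;\cL)$ has dimension $m+1$, it lies in
even degrees, and $\iota$ acts on it trivially.

Consequently $L=H^*_{S^1}(Z;\cL)$ is a free $\Q[u]$-module on
$\iota$-invariant generators of even degree. The same is true of
$L_0=H^*_{S^1}(M)$. By Lemma \ref{acyclic} and the choice of $t_0$, we have
$H^*_{S^1}(Z,M;\cL)=A$. This is a torsion module, so there is an exact sequence
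$$0\longrightarrow L\longrightarrow L_0\longrightarrow A\longrightarrow0,$$
in which the last map raises degrees by one. In particular $A$ lies in odd
degrees. Since $\iota^*u=-u$, the matrix of $L\to L_0$ in invariant bases has
entries in $\Q[u^2]$. Its elementary divisors are thus even powers of $u$, so
$e_1$ is even.

Reducing modulo $u$ identifies $A/uA$ with the image of the coboundary map
$\delta:H^*(M)\to H^{*+1}(Z,M;\cL)$, which commutes with $x$. The levels below
$t_0$ contribute nothing to the target, by the Gysin sequence. So the target is
$\bigoplus H^*(F;o)$, summed over the components of level $t_0$. It is
annihilated by $x^m$, since $x^m=0$ on $Y$. Thus $\delta(x^m)=0$ and $s\le m$.
Finally, $A\ne0$ implies $\delta(1)\ne0$, so one of these components has index
1. \fp

\section{A hypergeometric equation}\label{hyper}

We now pass to equivariant homology and let $T$ vary. Let $\Bbbk$ be $\Q$ or
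$\Z_{(\ell)}$ with $\ell$ large, and put
$$R=\Bbbk[T,T^{-1},(1-T)^{-1}],\qquad
E_i(X)=H^{S^1}_i(\tilde X;\Bbbk)\otimes_{\Bbbk[T^{\pm1}]}R.$$
The same notation is used for pairs.

\br{Rational functions}\label{ratl}
Since $H^1(\tilde\La;\Bbbk)=0$, the class $x$ has a unique equivariant
extension $\tilde x$ to $\tilde\La$ which restricts to $x$ on $M_0$. It is
invariant under $\iota$. After replacing $T$ by $T^{-1}$ if necessary, we have
$T^*\tilde x=\tilde x+u$. To see this, take a map $S^2\to M$ on which $x$ has
degree 1. Its circles of latitude define an equivariant map
$S^2\to\tilde\La$ sending the poles to adjacent copies of $M$. The weights of
$\tilde x$ at the poles differ by its degree on $S^2$, which is 1.

Thus $\tilde x$ restricts to $x+au$ on $M_a$. For $j\ge m$, cap product with
$u$ identifies the groups $H^{S^1}_{2j}(\tilde M;\Bbbk)$ with one another. We
identify them all with the space of rational functions
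$$v(\xi)=\sum_{a\in\Z}\sum_{i=0}^m\frac{v_{a,i}}{(\xi-a)^{i+1}},\qquad
v_{a,i}\in\Bbbk,$$
where the sum is finite. The terms with a pole at $a$ come from $M_a$, and the
value of $\tilde x^iu^{j-i}$ on $v$ is the sum of the residues of $\xi^iv$. The
operator $u^{-1}\tilde x$ multiplies by $\xi$ and discards the polynomial part.
We denote it by $\xi$. Also $(Tv)(\xi)=v(\xi-1)$, and $\iota$ sends $v(\xi)$ to
$\pm v(-\xi)$. Since $\xi T=T(\xi+1)$, the operator $\xi$ extends by the
Leibniz rule to $K_0=E_{2j}(M)$, a free $R$-module of rank $m+1$.

\br{The lattice at an integer level}\label{lattice}
Fix an integer $k\ge2$ and put $j=\la k+m$. Proposition \ref{cyclic} applies to
every residue field of $R$, and $R$ is factorial. So
$H_*(\tilde\La^k;\Bbbk)\otimes R$ is free of rank one in each of the degrees
$2\la k,2\la k+2,\dots,2j$, and zero otherwise. Cap product with $x$ maps each
of these groups isomorphically to the one below.

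The Gysin sequence now has the following consequences. The groups $E_i(\La^k)$
vanish for $i$ odd. The groups $E_{2i}(\La^k)$ with $i\ge j$ are identified by
$u$ with a single module $K$. If $\kappa\in K$ is the image of a generator of
the top nonequivariant homology, then $\kappa,\xi\kappa,\dots,\xi^m\kappa$ is a
basis of $K$. For $1\le i\le m+1$, the first $i$ basis elements span the kernel
of $u^i:K\to E_{2j-2i}(\La^k)$.

Over $\Q$, the equivariant homology of $(\tilde\La^k,\tilde M)$ vanishes in
high degrees, so $K=K_0$. Over $\Z_{(\ell)}$ it follows that
$K_0\subset K\subset K_0\otimes\Q$, and that $K/K_0=E_{2i}(\La^k,M)$ for large
$i$.

\bs{Proposition}\label{rho}
For each $k\ge2$ there are integers
$\beta_0\le\dots\le\beta_m\le\alpha_m\le\dots\le\alpha_0$, with
$\alpha_i+\beta_i$ independent of $i$, having the following property. Put
$$\rho(\xi)=\prod_{i=0}^m\ \prod_{a=\beta_i}^{\alpha_i}\frac1{\xi-a}.$$
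Then for every large $\ell$ there is $c\in\Q^\times$ such that $K$ is spanned
over $R$ by the elements $c\,\xi^i\rho$, $i\ge0$.
\es

\pf Take $\Bbbk=\Q$. Fix a lift of $Y_k$ to $\tilde\La$, and call it $Y_k$
again. By Lemma \ref{index}(b), the lower critical components contribute to
equivariant homology only in degrees less than $2\la k$. So
$H^{S^1}_{2j-1}(\tilde\La^k,\tilde M)$ is free of rank one over $\Q[T^{\pm1}]$,
on a generator $z$ corresponding to the fundamental class of $Y_k/S^1$. Let
$\rho=\partial z$, a rational function as in (\ref{ratl}).

The boundary map identifies $E_{2j-2i+1}(\La^k,M)$ with the kernel of $u^i$ in
(\ref{lattice}). Taking $i=1$ shows that $\rho$ is a unit multiple of $\kappa$.
The units of $\Q[T^{\pm1},(1-T)^{-1}]$ are rational multiples of the elements
$T^p(1-T)^q$. So the last assertion of the proposition holds for this $\rho$,
and we need only show that it is a constant multiple of the stated product.

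We first find a differential equation. Since $x^{m+1}=0$, there is a class
$\eta\in H^{2m}_{S^1}(\tilde\La)$ with $\tilde x^{m+1}=u\eta$. By the Gysin
sequence of $Y_k$, the group $H^{2m}_{S^1}(Y_k)$ is spanned by the monomials of
degree $m$ in $\tilde x$ and $u$. They satisfy a single relation
$f(\tilde x,u)=0$, which is monic in $\tilde x$. Write
$\eta|_{Y_k}=h(\tilde x,u)$, and set $u=1$ to obtain polynomials $f(\xi)$ and
$g(\xi)=\xi^{m+1}-h(\xi)$.

By (\ref{lattice}) with $i=m+1$, the classes $\tilde x^lu^{m-l}\cap z$ with
$0\le l\le m$ form a basis of $E_{2\la k-1}(\La^k,M)$. Consider the map from
this module to $E_{2\la k-1}(\La^k,\La^{<k})$. By Poincar\'e duality on
$Y_k/S^1$, its kernel is spanned by $f(\tilde x,u)\cap z$. The kernel also
contains $(\eta-h(\tilde x,u))\cap z$. Taking boundaries, we obtain
\begin{equation}\label{ode}
g(\xi)\rho=\gamma(T)\,f(\xi)\rho\qquad\text{for some }\gamma\in R.
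\end{equation}

Write $\rho=\sum_aT^a\rho_a(x)$, where $\rho_a$ is the principal part at $a$ in
the coordinate $x=\xi-a$. In this description $\xi$ acts as $\theta+x$, where
$\theta=T\,d/dT$. So the coefficients of $x^{-1},\dots,x^{-m-1}$ in
$e^{x\log T}\sum_aT^a\rho_a(x)$ solve the differential equation
$$g(\theta)y=\gamma(T)f(\theta)y.$$
They are linearly independent, because their Wronskian is the determinant of
the basis $\rho,\xi\rho,\dots,\xi^m\rho$. They are polynomials in $T^{\pm1}$
and $\log T$, so all singular points of the equation are regular. The equation
is monic of order $m+1$, and the coefficient of $\theta^m$ is a constant minus
$\gamma$. By Fuchs's criterion \cite[Ch.~XV]{in}, $\gamma$ is holomorphic at
$0$ and $\infty$ and has at most a simple pole at 1. Hence
$\gamma=(\gamma_0-\gamma_\infty T)/(1-T)$ for constants $\gamma_0$ and
$\gamma_\infty$. Equation (\ref{ode}) becomes
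$$P(\xi)\rho=T\,Q(\xi)\rho,$$
where $P=g-\gamma_0f$ and $Q=g-\gamma_\infty f$ are monic of degree $m+1$.

Now $\rho$ is a boundary in $\tilde\La$, so it is annihilated by every monomial
of degree $j-1$ in $\tilde x$ and $u$. This means that $\rho=O(\xi^{-j-1})$ at
infinity. Since $j>m$, the products $P\rho$ and $Q\rho$ have no polynomial part
to discard. So we have an identity of rational functions
$$P(\xi)\rho(\xi)=Q(\xi-1)\rho(\xi-1).$$

Let $d(a)$ be the order of the pole of $\rho$ at $a\in\Z$, counted negatively
at a zero. Then $d(a)-d(a-1)$ is the multiplicity of $a$ as a root of $P$,
minus the multiplicity of $a-1$ as a root of $Q$. We have $d(a)=0$ for $|a|$
large. Also $d(a_*)=m+1$ for some $a_*$, since the $\xi^i\rho$ span $K_0$. This
is possible only if all the roots $\beta_i$ of $P$ are integers at most $a_*$,
and all the roots $\alpha_i$ of $Q$ are integers at least $a_*$. The product in
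the statement then satisfies the same identity as $\rho$. Their quotient is a
periodic rational function, hence a constant.

Finally, $\iota z$ is another generator of the module generated by $z$. So
$\rho(-\xi)$ is a multiple of a translate of $\rho(\xi)$. With the roots
ordered as stated, this says that $\alpha_i+\beta_i$ is independent of $i$. \fp

\section{Proof of the main theorem for complex projective spaces}\label{primes}

Take $\Bbbk=\Z_{(\ell)}$, and let $\ell^{\,e}$ be the least power of $\ell$
which annihilates $K/K_0$. We compute $e$ in two ways.

\bs{Lemma}\label{morse}
Let $\ell>k/t_1$ be a large prime. If $\ell>k/t_0$, then $K=K_0$. Otherwise
$K/K_0\cong\bigoplus_{i=1}^sR/\ell^{\,e_i}R$. In either case $e$ is even and
$\ell^{-1}K_0\not\subset K$.
\es

\pf We compute $E_{2i}(\La^k,M)$ for large $i$ by the spectral sequence. A
critical component on which all isotropy groups have order prime to $\ell$
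contributes nothing in high degrees. The other components are the $\ell$-fold
iterates of the components $F$ of level at most $k/\ell$, since $\ell$ divides
the order of no isotropy group in $Y$. These $F$ have level at most $t_0$. By
(\ref{iter}) the iterate has the same orientation sheaf as $F$, and by Lemma
\ref{acyclic} the cover is trivial over it.

There are finitely many such $F$. After raising the bound in the definition of
a large prime, we may assume that each $B=H_*^{S^1}(F;o\otimes\Z_{(\ell)})$ is
free of finite rank, and that the operator $u'$ given by cap product with $u$
has a Jordan basis on it.

The circle acts on the iterate through its $\ell$th power. So the homotopy
quotient of the iterate is a circle bundle over the product of the homotopy
quotient of $F$ with $BS^1$, and its Euler class is $u'-\ell u$. If $F$ has
level less than $t_0$, then $B=0$ and the iterate contributes nothing. If $F$
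has level $t_0$, then $B$ lies in even degrees by Proposition \ref{even}. The
Gysin sequence then shows that the iterate contributes
$R\otimes B/(u'-\ell)B$ in each high even total degree. A Jordan block of size
$e_i$ gives $R/\ell^{\,e_i}R$. This proves the formulas for $K/K_0$.

Thus $e$ is $0$ or $e_1$, which is even. The submodule of $K/K_0$ killed by
$\ell$ has rank at most $s\le m$ over $R/\ell R$, so it cannot contain
$\ell^{-1}K_0/K_0$. \fp

For the second computation, let $\rho$ and $c$ be as in Proposition \ref{rho},
and let $v(c)$ be the $\ell$-adic valuation of $c$. Let $\ell^{\,\mu}$ be the
least power of $\ell$ which clears the denominators in the partial fraction
expansion of $\rho$. Since $K_0$ is stable under $\xi$,
\begin{equation}\label{exponent}
e=\max\big(0,\ \mu-v(c)\big).
\end{equation}
Fix an integer $a_*$ between $\beta_m$ and $\alpha_m$, and put
$$p(\xi)=\prod_{i=0}^m\ \prod_{a=\beta_i}^{\alpha_i-1}(\xi-a).$$

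\bs{Lemma}\label{const}
Let $\ell>k/t_1$ be a large prime. Then $v(c)\ge0$. Moreover, at every integer
$a\ge a_*$, the Taylor coefficients of $p$ of orders $0,\dots,m$ lie in
$c\,\Z_{(\ell)}$.
\es

\pf Multiplying $\rho$ by a polynomial with integer coefficients, we can obtain
$(\xi-a_*)^{-m-1}$. Under $\xi$ and $R$ this element generates $K_0$. So
$cK_0\subset K$, and $v(c)\ge0$ by Lemma \ref{morse}.

For a rational function $w$ as in (\ref{ratl}), define
$$I(w)=\sum_{a\ge a_*}\Res_{\xi=a}\,w(\xi)p(\xi),\qquad
J(w)=\sum_{l\in\Z}I(T^lw)\,T^{-l}\ \in\ \Q((T^{-1})).$$
The map $J$ commutes with $T$, and $1-T$ is invertible in $\Z((T^{-1}))$. So
$J$ extends to an $R$-linear map on $K_0\otimes\Q$.

We claim that $I(T^l\xi^i\rho)\in\Z$ for all $l$ and $i\ge0$. This number is
the sum of the residues at $a\ge a_*$ of $(\xi-l)^i\rho(\xi-l)p(\xi)$. For each
index $\nu$, the poles in $[\beta_\nu+l,\alpha_\nu+l]$ cancel against the zeros
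in $[\beta_\nu,\alpha_\nu-1]$ wherever the two intervals overlap. If $l<0$, all
remaining poles lie to the left of $a_*$, and the sum is zero. If $l\ge0$, none
of them does. The sum is then the total residue of an integer polynomial
divided by a monic integer polynomial, which is an integer.

Hence $J(K)\subset c\,\Z_{(\ell)}((T^{-1}))$. Since $K_0\subset K$, we may
apply this to $w=(\xi-a)^{-i-1}$ for $0\le i\le m$. For $a\ge a_*$, the
coefficient of $T^0$ in $J(w)$ is the $i$th Taylor coefficient of $p$ at $a$.
\fp

\bs{Proposition}\label{long}
We have $e_1\ge2m$.
\es

\pf Let $k\to\infty$, and put $\Delta=\alpha_0-\beta_0$, which depends on $k$.
If $\ell>\Delta$, the poles of $\rho$ are distinct modulo $\ell$, so $\mu=0$.
If also $\ell>k/t_1$, then $e=0$ by (\ref{exponent}) and Lemma \ref{const}. But
$e=e_1>0$ for every large prime between $k/t_1$ and $k/t_0$. All these primes
are therefore at most $\Delta$. By the prime number theorem,
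$\liminf\Delta/k\ge1/t_0$.

Pass to a subsequence along which each of the ratios
$$(\beta_i-\beta_0)/\Delta=(\alpha_0-\alpha_i)/\Delta$$
converges. Let $r$ be the number of indices $i$ for which the limit is zero, so
that $1\le r\le m+1$. Choose $\epsilon\in(0,\frac18)$ so small that $3\epsilon$
is less than every nonzero limit, and $(1-\epsilon)t_1>t_0$. Then choose primes
$\ell$ asymptotic to $(1-\epsilon)\Delta$. For $k$ large enough, $\ell$ is
large and exceeds $k/t_1$, so both lemmas apply.

Each residue class modulo $\ell$ contains at most two poles of $\rho$. If it
contains two, both lie within $\Delta-\ell\sim\epsilon\Delta$ of the ends of
$[\beta_0,\alpha_0]$, so their orders $r_1,r_2$ are at most $r$. Both orders
equal $r$ for the pair whose left member is
$\beta_0+\lfloor\epsilon\Delta/2\rfloor$. A class with a single pole
contributes no denominator. For a class with two poles, the largest denominator
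occurs in the residue. Up to a unit and terms of higher valuation, that residue
is
$$\binom{r_1+r_2-2}{r_1-1}\,\ell^{\,-(r_1+r_2-1)}.$$
The binomial coefficient is prime to $\ell$. Therefore $\mu=2r-1$.

Now let $a_0=\beta_0+\lfloor2\epsilon\Delta\rfloor$. This is a root of $p$ of
multiplicity $r$, and no other root is congruent to it modulo $\ell$. Also
$a_0+\ell\ge a_*$. We have
$$p(a_0+\ell+x)=(x+\ell)^r\,U(x),$$
where $U$ has integer coefficients and $U(0)$ is prime to $\ell$.

If $r\le m$, the coefficient of $x^r$ is prime to $\ell$. Then $v(c)=0$ by
Lemma \ref{const}, and $e=2r-1$ by (\ref{exponent}). This is impossible, since
$e$ is even. So $r=m+1$. In that case the coefficient of $x^m$ is congruent to
$(m+1)\ell\,U(0)$ modulo $\ell^2$. Hence $v(c)\le1$ and $e\ge2m$. By Lemma
\ref{morse}, $e=e_1$. \fp

\br{Conclusion}
By Proposition \ref{long}, $u^{2m-1}$ acts nontrivially on $A$. So some
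component $F$ of level $t_0$ has $\dim F/S^1\ge4m-2$, which forces $F=Y$. Thus
$t_0=1$, and $Y_1$ has index 1 by Proposition \ref{even}.

Suppose that there is a prime geodesic of length $1/b<1$, and let $F$ be its
critical component at level $1/b$. The $b$-fold iterate of $F$ lies in $Y_1$.
By (\ref{iter}), the negative bundle of $F$ is a subbundle of the restriction
of that of $Y_1$, which is an orientable line bundle. Since $\ind F$ is odd,
the two are equal. Hence $H^0_{S^1}(F;o)\ne0$, contrary to the choice of $t_0$.
So every prime geodesic has length 1, and the main theorem is proved. \fp

\section{Some final remarks}\label{final}

The main theorem fills the gaps left by \cite{gg,rw} in most dimensions.

\bs{Corollary}
Berger's conjecture holds for $M$ if $\dim M=4$ or if $\dim M$ is not divisible
by $4$.
\es

\pf Choose two points of $M$ which are not conjugate along any geodesic.
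Finitely many geodesics of length at most 1 join them. All the others are
obtained by adding whole periods, and each period raises the index by a fixed
positive number. So the Betti numbers of $\Omega M$ are bounded over every
field. McCleary \cite{mc} proved that, for a simply connected finite complex,
boundedness over $\F_p$ implies that the cohomology algebra over $\F_p$ has a
single generator.

In particular $H^*(M;\F_p)$ is never nonzero in two consecutive degrees. So
$H^*(M;\Z)$ is torsion-free, and it is of the form $\Z[x]/(x^{m+1})$. If $m=1$,
then $M$ is a homotopy sphere, hence a topological sphere. The conjecture then
follows from \cite{gg} in dimension 2, from the main theorem in dimension 3,
and from \cite{rw} in higher dimensions. If $m\ge2$, then $x$ has degree 2, 4
or 8 by Adams's theorem \cite{ad}. The hypothesis on the dimension leaves only
degree 2, and the main theorem applies. \fp

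\br{Remark}
Some use of the involution is unavoidable. Katok's irreversible Finsler metrics
on $S^3$ and $\C P^m$ can be chosen so that all geodesics are closed but their
lengths differ \cite{zi}. Those on $S^3$ can have isolated short geodesics,
which (\ref{par3}) excludes. Those on $\C P^m$ can have an isolated shortest
geodesic, which would give $e_1=1$ and is excluded by Proposition \ref{even}.

\end{document}
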